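\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newtheorem{prop}[theo]{Proposition}

\def\q{\hspace*{\fill}$\Box$\medskip}
\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The monochromatic cycle partition number of complete bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $bcp(r)$ be the least $t$ such that, for all large $n$, every $r$-edge-coloring of $K_{n,n}$ admits a partition of the vertex set into at most $t$ monochromatic cycles. Haxell \cite{Hax} proved that $bcp(r)$ is finite, Lang--Stein \cite{LS} proved that it is at most $4r^2$, and Li--Wang \cite{LW} recently disproved the conjectured value $2r-1$ of its analogue for paths. We determine it asymptotically:
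$$bcp(r)=r\ln r+O(r\ln\ln r).$$
More generally, the number of disjoint monochromatic cycles needed to cover all but an $\eps$-fraction of the vertices is $rL+O(r\ln L)$, where $L=\ln\min\{r,1/\eps\}$. The same formulas hold for paths. We also show that $(4/5+o(1))r\ln r$ cycles suffice for large complete graphs, so the two problems have different asymptotics.
\end{abstract}

\section{Introduction}
For a bipartite graph $H$, the bipartite Ramsey number $br^r(H)$ is the least $n$ for which a monochromatic $H$ appears in every $r$-edge-coloring of $K_{n,n}$. For two colors, the values for paths were found by Gy\'arf\'as and Lehel \cite{GL} and by Faudree and Schelp \cite{FS}, and the determination for even cycles was completed by Yan and Peng \cite{YP}. For three colors see Buci\'c, Letzter and Sudakov \cite{BLS} and Ai and Yin \cite{AY}. For many colors, DeBiasio, Gy\'arf\'as, Krueger, Ruszink\'o and S\'ark\H ozy \cite{DGKRS} and Buci\'c, Letzter and Sudakov \cite{BLS1} showed that $br^r(C_{2m})=(2r-O(1))m$ for large $m$. So in the worst $r$-coloring of $K_{n,n}$, a longest monochromatic cycle covers about $n/(2r)$ vertices of each part.

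How much can be covered by several disjoint monochromatic cycles, and how many are needed to cover everything? As usual, single vertices and single edges count as cycles here. Let $f_r(\eps)$ be the least $t$ such that, for all large $n$, every $r$-edge-coloring of $K_{n,n}$ has at most $t$ vertex-disjoint monochromatic cycles covering all but at most $\eps n$ vertices of each part. Put $bcp(r)=f_r(0)$, and let $cp(r)$ be the corresponding partition number for large complete graphs. Partial covering problems of this kind were proposed by Gy\'arf\'as, S\'ark\"ozy and Selkow \cite{GSS}.

Erd\H os, Gy\'arf\'as and Pyber \cite{EGP} proved that $cp(r)=O(r^2\log r)$, and conjectured that $r$ cycles suffice and that $bcp(r)$ is finite. Haxell \cite{Hax} confirmed the second conjecture with the bound $O((r\log r)^2)$; see also \cite{PRR}. Pokrovskiy \cite{Pok} refuted the first, and conjectured that $2r-1$ monochromatic paths always partition $K_{n,n}$. This was recently disproved by Li and Wang \cite{LW} for large $r$, and by Liu and Wu \cite{LiuWu} for $r=4$. We refer to \cite{Gy,DP} for further background. To our knowledge, the best general bounds in the literature are the following.

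\begin{theo}(\cite{GRSS}, \cite{LS}, \cite{LW})
For $r\ge2$ we have $cp(r)\le100r\log r$ and $bcp(r)\le4r^2$. Some $r$-edge-colored complete graphs cannot be partitioned into fewer than $(1-o(1))r\log\log r$ monochromatic paths.
\end{theo}

We begin with a lower bound. The coloring is a blow-up of a variant of Gy\'arf\'as's example for covers by monochromatic components (see \cite{CFGLT}).

\begin{prop}\label{lower}
Let $4\le L\le\ln r$ and let $n$ be large. There is an $r$-edge-coloring of $K_{n,n}$ in which any $t\le r(L-3\ln L-6)$ disjoint monochromatic paths leave more than $e^{-L}n$ vertices of one part uncovered.
\end{prop}
{\em Proof of Proposition \ref{lower}.} Let $X,Y$ be the parts, and let $m=\lfloor r/L\rfloor\ge r/(2L)$. Split $Y$ as evenly as possible into classes $Y_1,\dots,Y_m$. Split $X$ as evenly as possible into sets $X_\pi$, one for each injection $\pi:[m]\to[r]$. Give the edges between $X_\pi$ and $Y_j$ the color $\pi(j)$. A path of color $i$ with at least one edge meets exactly one class $Y_j$, and it meets $X_\pi$ only if $\pi(j)=i$.

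Take $t$ disjoint monochromatic paths. Let $t_j$ be the number of those that have an edge and meet $Y_j$. Call $j$ {\em light} if $t_j\le r/L$. At most $L^2$ indices are not light, and the paths meeting their classes cover at most $L^2\lceil n/m\rceil+t$ vertices of $X$.

Choose $\pi$ uniformly at random and reveal its values one at a time. Each value is uniform on a set of at least $r-m$ colors. So the probability that, for every light $j$, the color $\pi(j)$ appears on none of the $t_j$ paths meeting $Y_j$ is at least
$$\prod_{j\ \rm light}\Big(1-\frac{t_j}{r-m}\Big)\ge\exp\Big(-\frac{t}{r(1-2/L)}\Big)\ge e^{-t/r-4}\ge e^2L^3e^{-L}.$$
Here we used $1-z\ge e^{-z/(1-z)}$ and $t\le rL$. For such $\pi$, no path with an edge meets both $X_\pi$ and a light class. Hence at least $(e^2L^3e^{-L}-2L^3/r-o(1))n>e^{-L}n$ vertices of $X$ are uncovered.\q

Our main theorem says that this coloring is asymptotically the worst one, for partitions and for partial covers alike.

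\begin{theo}\label{main}
Let $0\le\eps<1$ and $L=\ln\min\{r,1/\eps\}$, where $1/0=\infty$. If $L\ge4$, then
$$rL-3r\ln L-6r<f_r(\eps)\le rL+56\,r\ln L+O(r),$$
with an absolute implied constant. In particular,
$$bcp(r)=r\ln r+O(r\ln\ln r).$$
The same bounds hold with paths in place of cycles.
\end{theo}

Thus, if $t/r\to\infty$ and $t\le(1-\delta)r\ln r$ for a fixed $\delta>0$, the proportion of vertices that $t$ disjoint monochromatic cycles must miss in the worst coloring is $e^{-(1+o(1))t/r}$. The bipartite Ramsey numbers, applied one cycle at a time, guarantee only about $e^{-t/(2r)}$. In the long run one can therefore cover at twice the rate that is optimal for a single cycle.

Clearly $cp(r)\le bcp(r)+1$. The method shows that complete graphs need strictly fewer cycles.

\begin{theo}\label{complete}
$cp(r)\le\frac45\,r\ln r+O(r\ln\ln r)$.
\end{theo}

Section \ref{sec2} derives both theorems from two key lemmas, which are proved in Section \ref{sec3}.

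{\bf Notations.} $G(X,Y)$ is a bipartite graph with parts $X$ and $Y$. For a subgraph $C$, $|C|$ is the number of vertices incident with its edges, $N_C(v)$ and $d_C(v)$ are the neighborhood and degree of $v$ in $C$, $d_C(v,S)=|N_C(v)\cap S|$, and $e_C(S,T)$ is the number of edges of $C$ between $S$ and $T$. For a family $\F$ of subgraphs, $G_\F$ is their union and $N_\F(S)$ is the neighborhood of $S$ in $G_\F$. A set $A$ contained in one part has {\em load at most $\lambda$} in $\F$ if $|S|\le\lambda|N_\F(S)|$ for all $S\subseteq A$. This property survives enlarging $\F$. Loads add: a union of sets of loads at most $\lambda_1,\dots,\lambda_k$ in the same part has load at most $\lambda_1+\dots+\lambda_k$.

\section{Proofs of Theorems \ref{main} and \ref{complete}}\label{sec2}

Proposition \ref{lower} gives the lower bound, and every cycle has a spanning path. So it remains to prove the upper bounds for cycles.

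Here is an outline. By {\L}uczak's method \cite{Luc}, it suffices to find few monochromatic components of a reduced graph whose union has an almost perfect matching. We verify Hall's condition for that union. First, $O(r)$ random components make all sets expand, except inside a small set in each part (Lemma \ref{expand}). The main task is to shrink these two sets by a factor $e^{L}$ (Lemma \ref{key}). Treating them separately would cost about $2rL$ components, so we must work on both at once. There is always a component containing a $1/r$ fraction of their union, but it may be so lopsided that most of these vertices find no partner in it. We overcome this by carrying along a probability distribution of possible leftover sets on each side, in which every vertex is unlikely to be left over. The two sides are independent, so a typical edge between leftover vertices has ends with many spare neighbors in its color. When $L\ge\ln r$, another $2r$ components take care of what remains (Lemma \ref{finish}).

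An {\em $(r,N,\gamma)$-system} is a bipartite graph $G(X,Y)$ with $|X|=|Y|=N$, together with a partition of its edges into subgraphs called {\em pieces}, such that every vertex is incident with at most $r$ pieces and has at most $\gamma N$ non-neighbors in the other part. It is {\em symmetric} if $X$ and $Y$ are copies of one set and every piece is invariant under exchanging the two copies. In Lemmas \ref{expand}--\ref{matching} and in Section \ref{sec3}, $G$ is an $(r,N,\gamma)$-system and
\begin{equation}\label{standing}
L\ge100,\qquad\gamma\le e^{-L}/100,\qquad N\ge100re^L.
\end{equation}

\begin{lemma}\label{expand}
There is a family $\F_0$ of at most $2^{39}r$ pieces such that $G_{\F_0}$ has an edge between any $S\subseteq X$ and $T\subseteq Y$ with $|S|,|T|\ge N/64$.
\end{lemma}

\begin{lemma}\label{key}
Let $B_X\subseteq X$ and $B_Y\subseteq Y$ have size at most $N/64$. There are a family $\F_1$ of at most $rL+56r\ln L+29r$ pieces and sets $E_X\subseteq B_X$, $E_Y\subseteq B_Y$ of size at most $e^{-L}N/25$ such that $B_X\setminus E_X$ and $B_Y\setminus E_Y$ have load at most $1/4$ in $\F_1$. If $G$ is symmetric and $B_Y=\emptyset$, the term $rL$ can be replaced by $\frac45rL$.
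\end{lemma}

The next lemma is a variant of a result of Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy and Szemer\'edi \cite{GRSS1} on connected matchings.

\begin{lemma}\label{finish}
Let $E\subseteq X$ with $|E|\le N/(25r)$. There is a family of at most $r$ pieces in which all but at most $\gamma N$ vertices of $E$ form a set of load at most $1/25$.
\end{lemma}
{\em Proof of Lemma \ref{finish}.} Write $C(xy)$ for the piece containing the edge $xy$. For $y\in Y$, let $E_y$ be the set of neighbors of $y$ in $E$, and let $\phi(y)=\sum_{x\in E_y}1/d_{C(xy)}(x)$. Then $\sum_y\phi(y)\le r|E|$, so $\phi(y)\le1/25$ for some $y$. Let $\F$ consist of the pieces incident with $y$. If $x\in S\subseteq E_y$, then $d_{C(xy)}(x)\le|N_\F(S)|$. Hence $|S|\le\phi(y)|N_\F(S)|$. Finally, $|E\setminus E_y|\le\gamma N$.\q

\begin{lemma}\label{matching}
There is a family $\F$ of at most $rL+56r\ln L+O(r)$ pieces such that $G_\F$ has a matching missing at most $e^{-L}N/25$ vertices of each part, and at most $\gamma N$ vertices of each part if $L\ge\ln r$. If $G$ is symmetric, the term $rL$ can be replaced by $\frac45rL$.
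\end{lemma}
{\em Proof of Lemma \ref{matching}.} Take $\F_0$ from Lemma \ref{expand}. Let $B_X$ be a largest subset of $X$ with $|B_X|\le N/4$ and $|N_{\F_0}(B_X)|\le2|B_X|$. A set of size at least $N/64$ has more than $63N/64$ neighbors, so $|B_X|<N/64$. By maximality,
\begin{equation}\label{outside}
|N_{\F_0}(S)|\ge2|S|\quad\mbox{for all }S\subseteq X\setminus B_X\mbox{ with }|S|<N/64.
\end{equation}
Define $B_Y$ in the same way and apply Lemma \ref{key}. If $G$ is symmetric, apply that lemma to $B_X$ and $\emptyset$ instead, and let $B_Y,E_Y$ be the copies of $B_X,E_X$ in $Y$. If $L\ge\ln r$, also apply Lemma \ref{finish} to $E_X$ and to $E_Y$, and replace each by its exceptional subset of size at most $\gamma N$. Let $\F$ consist of all the pieces chosen. Then $B_X\setminus E_X$ and $B_Y\setminus E_Y$ have load at most $1/2$ in $\F$.

Suppose that a maximum matching of $G_\F$ misses $k$ vertices of each part. By K\"onig's theorem there are $S\subseteq X$ and $T\subseteq Y$ with $|S|+|T|=N+k$ and no edge of $G_\F$ between them. One of them, say $S$, has size less than $N/64$. By (\ref{outside}),
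$$|S|\le|S\setminus B_X|+|S\cap(B_X\setminus E_X)|+|E_X|\le|N_\F(S)|+|E_X|.$$
Since $|N_\F(S)|\le N-|T|=|S|-k$, we get $k\le|E_X|$.\q

The passage from matchings to cycles uses standard tools. A pair $(A,B)$ is {\em $\xi$-regular} in a color if the density of that color changes by at most $\xi$ on passing to subsets of sizes at least $\xi|A|$ and $\xi|B|$. A {\em $(\xi,s)$-cluster graph} in an $r$-edge-colored host graph has disjoint $s$-sets of host vertices, called {\em clusters}, as its vertices. Each of its edges carries a color in which the corresponding pair is $\xi$-regular with density at least $1/(2r)$.

The following form of Szemer\'edi's Regularity Lemma comes from the multicolor version (see \cite{KS}). One gives each regular pair its most frequent color, discards the clusters lying in many irregular pairs and, for (ii), cuts each cluster in half.

\begin{theo}\label{reg}
Given $r$, $\xi>0$ and $N_0$, there is $N_1$ such that the following holds for large $n$. Every $r$-edge-colored $K_{n,n}$ or $K_n$ has a $(\xi,s)$-cluster graph on clusters $X_1,\dots,X_N,Y_1,\dots,Y_N$, where $N_0\le N\le N_1$, with these properties. The clusters contain all but a $\xi$-fraction of the vertices. Each $X_i$ is adjacent to all but at most $\xi N$ of the $Y_j$, and vice versa. Moreover,

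(i) for $K_{n,n}$, the $X_i$ lie in one part and the $Y_j$ in the other;

(ii) for $K_n$, no $X_iY_i$ is an edge, and for $i\ne j$ the four pairs between $\{X_i,Y_i\}$ and $\{X_j,Y_j\}$ are either all non-edges or all edges of one color.
\end{theo}

\begin{lemma}\label{core}
Let $\xi\le\xi_0(r)$ and let $s$ be large. Every edge of a $(\xi,s)$-cluster graph has a {\em core}: subsets $A,B$ of its two clusters, with $|A|=|B|\ge(1-\xi)s$ and the following property. Delete the same number, at most $s/(8r)$, of vertices from $A$ and from $B$. Then any remaining $x\in A$ and $y\in B$ are the ends of a path, in the color of the edge, whose vertex set is the rest of $A\cup B$.
\end{lemma}
{\em Proof of Lemma \ref{core}.} Remove $\lfloor\xi s\rfloor$ vertices from each cluster, including all those of degree less than $(1/(2r)-\xi)s$ in the pair. After any permitted deletion, the pair is balanced and $2\xi$-regular, with minimum degree at least $s/(4r)$. By the Blow-up Lemma \cite{KSS}, such a pair has a spanning path between any two vertices on opposite sides (see also \cite{Hax,DP}).\q

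\begin{lemma}\label{lift}
Let $\xi\le\xi_0(r)$, and let $s$ be large in terms of $r,\xi,N_1$. Let $M$ be a matching contained in the union of $t$ monochromatic components of a $(\xi,s)$-cluster graph with at most $2N_1$ clusters. Then the host has at most $t$ disjoint monochromatic cycles, none a single vertex, which cover all but at most $2\xi s$ vertices of every cluster met by $M$.
\end{lemma}
{\em Proof of Lemma \ref{lift}.} Fix a core $(A_e,B_e)$ for each $e\in M$. In each component, order the edges of $M$ cyclically as $e_1,\dots,e_k$. For each $i$ take a path $Z_0\dots Z_\ell$ of that component from the cluster of $B_{e_i}$ to the cluster of $A_{e_{i+1}}$.

We replace these paths, one at a time, by disjoint host paths of the same color that start in $B_{e_i}$, end in $A_{e_{i+1}}$ and use one vertex of each $Z_j$. Altogether they use at most $2N_1^2$ vertices, so at least $s/2$ vertices of each $Z_j$ are always available. By regularity and backward induction on $j$, all but at most $\xi s$ available vertices of $Z_j$ start a suitable path through $Z_{j+1},\dots,Z_\ell$. So the host paths exist.

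Each core now has one designated path end on each side. Delete from it the other used vertices, and further vertices to restore balance, at most $2N_1^2$ in all on each side. Join the two ends by Lemma \ref{core}. This gives one cycle for each component that contains an edge of $M$.\q

\begin{theo}\label{onesided}(\cite{GRSS1}; see also \cite{Gy})
Let the complete bipartite graph with parts $A$ and $W$ be $r$-edge-colored, where $|A|\ge n_0(r)$ and $|A|\ge2r|W|$. Then $W$ can be covered by at most $3r$ disjoint monochromatic cycles.
\end{theo}

{\em Proof of Theorems \ref{main} and \ref{complete}.} Replacing $L$ by $\max\{L,100\}$ changes the bounds by $O(r)$. So let $L\ge100$, where $L\ge\ln(1/\eps)$ or $L\ge\ln r$. For Theorem \ref{complete} we take $L\ge\ln r$. Let $t$ be the bound of Lemma \ref{matching}, in its symmetric form when the host is complete.

\begin{claim}\label{almost}
For every $\eta>0$ and all large $n$, the host has at most $t$ disjoint monochromatic cycles, none a single vertex, that miss at most an $(e^{-L}/25+\eta)$-fraction of its vertices. If $L\ge\ln r$, they miss at most an $\eta$-fraction.
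\end{claim}
{\em Proof.} Apply Theorem \ref{reg} with $\xi=\min\{\eta/4,e^{-L}/100,\xi_0(r)\}$ and $N_0\ge100re^L$. The edges $X_iY_j$ of the cluster graph form an $(r,N,\xi)$-system, where two edges belong to the same piece if they lie in the same monochromatic component of the cluster graph. In case (ii) the system is symmetric. Apply Lemmas \ref{matching} and \ref{lift}. Apart from the unmatched clusters, at most a $3\xi$-fraction of the vertices is missed.\q

These cycles meet the two parts of $K_{n,n}$ equally. So if $L\ge\ln(1/\eps)$, Claim \ref{almost} with $\eta=e^{-L}/2$ gives $f_r(\eps)\le t$.

Now let $L\ge\ln r$. We obtain a partition by reserving a regular pair, as in \cite{Hax}. Apply Theorem \ref{reg} with $\xi=\xi_0(r)$ and $N_0=4$, and let $(A,B)$ be a core of any edge $X_iY_j$. Its clusters have size $s\ge\beta n$, where $\beta>0$ depends only on $r$. Remove $A\cup B$ and apply Claim \ref{almost} to the remaining host with $\eta=\beta/(8r)$.

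The uncovered vertices form two sets $W_1,W_2$ of the same size $\ell\le s/(8r)$, with $W_1$ completely joined to $B$ and $W_2$ to $A$. (In a complete host, we may first have to use one uncovered vertex as a cycle.) By Theorem \ref{onesided}, at most $3r$ disjoint monochromatic cycles between $W_1$ and $B$ cover $W_1$. Discard those that are single vertices of $B$, and extend those that are single vertices of $W_1$ to edges. The cycles then use exactly $\ell$ vertices of $B$. Cover $W_2$ in the same way, using exactly $\ell$ vertices of $A$. By Lemma \ref{core}, applied to two adjacent vertices, one more cycle covers the rest of $A\cup B$. We have used at most $t+6r+2$ cycles.\q

\section{Proofs of Lemmas \ref{expand} and \ref{key}}\label{sec3}

\subsection{Proof of Lemma \ref{expand}}

We choose the pieces at random. There are too many pairs $(S,T)$ for a union bound, so we use a Gaussian comparison in the spirit of Maurer's vector contraction inequality \cite{Mau}.

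\begin{theo}\label{SF}(Sudakov--Fernique; see \cite[Theorem 7.2.11]{Ver})
Let $(W_i)$ and $(W_i')$ be centered Gaussian processes on a finite index set, with $\E(W_i-W_j)^2\le\E(W_i'-W_j')^2$ for all $i,j$. Then $\E\max_iW_i\le\E\max_iW_i'$.
\end{theo}

{\em Proof of Lemma \ref{expand}.} Let $K=2^{36}$. Put each piece $C$ into $\F_0$ independently with probability $p_C=\min\{1,K|C|/N\}$, and let $I_C$ be the indicator of this event. Since $\sum_C|C|\le2rN$, we have $\E|\F_0|\le2Kr$. From now on, sums run over the pieces with $p_C<1$. Let
$$D=\max_{S\subseteq X,\,T\subseteq Y}\ \sum_C\Big(1-\frac{I_C}{p_C}\Big)e_C(S,T).$$
Then $D\ge0$. If $G_{\F_0}$ has no edge between $S$ and $T$, then $e_G(S,T)\le D$.

We symmetrize. Jensen's inequality allows us to replace $1$ by $I_C'/p_C$, where $(I_C')$ is an independent copy of $(I_C)$. Inserting independent random signs $\sigma_C$ then gives $\E D\le2\,\E\max_{S,T}\sum_C\sigma_C(I_C/p_C)e_C(S,T)$. Let $g_C$ be independent standard Gaussians. As $\E|g_C|=\sqrt{2/\pi}$, another use of Jensen's inequality gives
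$$\E D\le\sqrt{2\pi}\ \E\max_{S,T}W_{S,T},\qquad W_{S,T}=\sum_Cg_C\frac{I_C}{p_C}e_C(S,T).$$
With further independent standard Gaussians $g_{C,v}$, define
$$W'_{S,T}=\sum_C\frac{I_C\sqrt{|C|}}{p_C}\Big(\sum_{x\in X}g_{C,x}d_C(x,T)+\sum_{y\in Y}g_{C,y}d_C(y,S)\Big).$$
The difference $e_C(S,T)-e_C(S',T')$ equals
$$\sum_{x\in S}\big(d_C(x,T)-d_C(x,T')\big)+\sum_{y\in T'}\big(d_C(y,S)-d_C(y,S')\big),$$
which has at most $|C|$ nonzero terms. By the Cauchy--Schwarz inequality, $W$ and $W'$ satisfy the hypothesis of Theorem \ref{SF} once the $I_C$ are fixed. Moreover,
$$W'_{S,T}=\sum_{v\in S\cup T}\Gamma_v,\qquad\mbox{where}\quad\Gamma_v=\sum_C\frac{I_C\sqrt{|C|}}{p_C}\sum_{w\in N_C(v)}g_{C,w}.$$
We have $\E\Gamma_v^2=\sum_C|C|d_C(v)/p_C\le N^2/K$. Therefore
$$\E D\le\sqrt{2\pi}\sum_v\E|\Gamma_v|<6N^2/\sqrt K.$$
By Markov's inequality, some outcome has $|\F_0|\le6Kr<2^{39}r$ and $D\le18N^2/\sqrt K<2^{-13}N^2$. If $|S|,|T|\ge N/64$, then $e_G(S,T)\ge|S|(|T|-\gamma N)\ge2^{-13}N^2>D$. So $G_{\F_0}$ has an edge between $S$ and $T$.\q

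\subsection{Proof of Lemma \ref{key}}

To {\em serve} a vertex by a piece $C$ is to assign to it some of its neighbors in $C$, called its {\em leaves}. If the vertices of a set receive pairwise disjoint sets of $\kappa$ leaves from pieces of $\F$, then the set has load at most $1/\kappa$ in $\F$. We first construct the distribution of leftover sets.

\begin{lemma}\label{start}
Let $B$ be a subset of one part with $|B|\le N/64$, and let $0<\theta<1$. Call $(\cP,U)$ {\em admissible} if $\cP$ is a family of at most $\lceil4r\ln(1/\theta)\rceil$ pieces, $U\subseteq B$, and $B\setminus U$ has load at most $1/8$ in $\cP$. There is a probability distribution on admissible pairs such that $\Pr(v\in U)\le\theta$ for every vertex $v$.
\end{lemma}
{\em Proof of Lemma \ref{start}.} We may assume that $\emptyset\ne B\subseteq X$. By the minimax theorem, it suffices to find, for each probability measure $w$ on $B$, an admissible pair with $w(U)\le\theta$. Start with $U=B$. In each step we choose one piece, serve some vertices of $U$ by it with $8$ new leaves each, and remove them from $U$. It is enough to show that a step can always remove weight at least $w(U)/(4r)$.

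Let $Z$ be the set of leaves used so far, so $|Z|\le N/8$. Let $U^+=\{x\in U: w(x)\ge32w(U)/N\}$. Since $|U|\le N/64$, we have $w(U^+)\ge w(U)/2$. Say that a piece $C$ {\em suits} $x\in U^+$ if $d_C(x,Y\setminus Z)\ge N/(4r)$. For each $x\in U^+$, all but at most $\gamma N+|Z|+N/4<N/2$ vertices of $Y$ are joined to $x$ by a piece that suits $x$. Hence some $y\in Y$ is joined in this way to vertices of total weight at least $w(U)/4$. One of the pieces $C$ incident with $y$ therefore suits vertices of total weight at least $w(U)/(4r)$.

Any $\lfloor N/(32r)\rfloor$ or fewer of these vertices can be served greedily by $C$. If there are no more than that, serve them all. Otherwise serve exactly that many; their weight is at least $\frac{N}{64r}\cdot\frac{32w(U)}{N}=\frac{w(U)}{2r}$.\q

{\em Proof of Lemma \ref{key}.} Put $\theta=L^{-7}$ and $\kappa=\lceil16L\rceil\le17L$. Apply Lemma \ref{start} to $B_X$ and to $B_Y$. Call the outcomes of positive probability {\em $X$-scenarios} and {\em $Y$-scenarios}, respectively. A scenario $\omega$ has a probability $\Pr(\omega)$, a family $\cP_\omega$ and a set $U_\omega$. We run a deterministic procedure on all scenarios simultaneously. The sets $U_\omega$ only shrink, and the probabilities never change.

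A {\em node} is a pair $p=(\omega,v)$ with $v\in U_\omega$. Its weight is $\mu(p)=\Pr(\omega)$. Let $a$ and $b$ be the current total weights of the nodes of $X$-scenarios and of $Y$-scenarios. These are the expected sizes of the two leftover sets. At all times,
\begin{equation}\label{spread}
\mbox{the nodes $(\omega,v)$ with a given vertex $v$ have total weight at most $\theta$.}
\end{equation}

Let $u_j=2^{-j}\theta N$, and let $J$ be least with $u_J\le e^{-L}N/100$. Then $1\le J\le2L$ and $u_J>e^{-L}N/200$. The procedure has phases $j=0,\dots,J-1$. Phase $j$ starts with $a+b\le u_j$ and ends with $a+b\le u_{j+1}$. Initially $a+b\le\theta(|B_X|+|B_Y|)\le u_0$.

We describe phase $j$. Write $u=u_j$ and $h=\lceil Lu/r\rceil$. By (\ref{standing}), $h\le2Lu/r$ and $\gamma N\le u$. First {\em abandon} every scenario with $|U_\omega|>L^2u$, by setting $U_\omega=\emptyset$. Then set $Z_\omega=\emptyset$ in every scenario. During the phase, a vertex served in scenario $\omega$ receives $\kappa$ leaves outside $Z_\omega$. These leaves are added to $Z_\omega$, and the vertex is removed from $U_\omega$. Thus $|Z_\omega|\le\kappa L^2u$ throughout the phase.

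A piece $C$ is {\em good} for a node $(\omega,v)$ if $v$ has at least $\kappa h$ neighbors in $C$ outside $Z_\omega$. If $C$ is good for each of $h$ or fewer nodes of one scenario, their vertices can all be served greedily by $C$.

{\em Private steps.} If a piece $C$ is good for at least $h$ nodes of a scenario $\omega$, add $C$ to $\cP_\omega$ and serve $h$ of the corresponding vertices in that scenario. Repeat this as long as possible. Afterwards,
\begin{equation}\label{few}
\mbox{every piece is good for fewer than $h$ nodes of each scenario.}
\end{equation}
If now $a+b\le u/2$, the phase ends. Otherwise we make one common step and return to private steps.

{\em Common steps.} In a common step we choose pieces that every scenario may use. Let $g(C)$ be the total weight of the nodes for which $C$ is good. By (\ref{few}), choosing $C$ allows us to serve all these nodes, which decreases $a+b$ by $g(C)$.

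A vertex $w$ in the part opposite to $v$ is {\em bad} for the node $(\omega,v)$ if $w\in Z_\omega$, or if $vw$ is not an edge of a piece that is good for this node. The number of bad vertices for any node is at most
\begin{equation}\label{bad}
\gamma N+|Z_\omega|+r\kappa h\le(1+17L^3+34L^2)u\le L^4u.
\end{equation}
By (\ref{spread}), the nodes whose vertices are bad for a given node have total weight at most $u/L^3$.

The first claim adapts the averaging argument for monochromatic double stars due to Mubayi \cite{Mub} and Liu, Morris and Prince \cite{LMP}.

\begin{claim}\label{gain}
At every common step, some piece $C$ has $g(C)\ge(1-2/L)(a+b)/r$.
\end{claim}
{\em Proof.} Recall that $a+b>u/2$. By symmetry we may assume that $a\ge b$.

{\em Case 1.} $b<(a+b)/L$.

By (\ref{bad}) and $u\le\theta N$, each node has at most $N/L$ bad vertices. So the nodes of $X$-scenarios for which a suitable $y\in Y$ is not bad have total weight at least $(1-1/L)a$. Each of them has a good piece incident with $y$. One of these at most $r$ pieces therefore has $g(C)\ge(1-1/L)a/r\ge(1-2/L)(a+b)/r$.

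{\em Case 2.} $b\ge(a+b)/L$.

Join a node $p=(\omega,x)$ of an $X$-scenario to a node $p'=(\omega',y)$ of a $Y$-scenario if $y$ is not bad for $p$ and $x$ is not bad for $p'$. Give this edge weight $\mu(p)\mu(p')$, and label it by the piece containing $xy$. The total weight $e$ of the edges is at least $ab-(a+b)u/L^3$. Since $ab/(a+b)\ge b/2>u/(4L)$, we get $e\ge(1-4/L^2)ab$.

Let $\Delta_C(p)$ be the total weight of the nodes joined to $p$ with label $C$. The piece $C$ is good for both ends of any edge labeled $C$. Hence $g(C)\ge\Delta_C(p)+\Delta_C(p')$ for each such edge $pp'$. Each node sees at most $r$ labels, so two applications of the Cauchy--Schwarz inequality give
$$\sum_p\mu(p)\sum_C\Delta_C(p)^2\ge\frac1r\sum_p\mu(p)\Big(\sum_C\Delta_C(p)\Big)^2\ge\frac{e^2}{ra},$$
where $p$ runs over the nodes of $X$-scenarios. The corresponding sum for $Y$-scenarios is at least $e^2/(rb)$. Together these two sums equal the weighted sum of $\Delta_C(p)+\Delta_C(p')$ over all edges. So the label $C$ of some edge satisfies
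$$g(C)\ge\frac er\Big(\frac1a+\frac1b\Big)=\frac{e}{ab}\cdot\frac{a+b}{r}\ge\Big(1-\frac2L\Big)\frac{a+b}r.$$\q

\begin{claim}\label{gain2}
Let $G$ be symmetric and $B_Y=\emptyset$. At every common step, either some piece has $g(C)\ge5a/(4r)$, or nodes of total weight at least $0.74a$ can be served using at most $r$ pieces.
\end{claim}
{\em Proof.} Here $b=0$ and $a>u/2$. Put $m=5a/(4r)$, and suppose that $g(C)<m$ for all $C$. Identify $X$ with $Y$. Join two nodes $p=(\omega,x)$ and $p'=(\omega',y)$ if $y$ is not bad for $p$ and $x$ is not bad for $p'$. Label the edge by the piece containing $xy$, and define $\Delta_C$ as before. The ordered adjacent pairs have total weight $e\ge a^2-2au/L^3\ge0.999a^2$.

Each node sees at most $r$ labels. Summing over ordered adjacent pairs, with $C$ denoting the label of the pair, we obtain
$$\sum_{(p,p')}\mu(p)\mu(p')\Big(\frac1{\Delta_C(p)}+\frac1{\Delta_C(p')}\Big)\le2ra=\frac{2.5a^2}{m}.$$
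Call the pair {\em heavy} if $\Delta_C(p)+\Delta_C(p')\ge1.01m$. The bracket is always at least $2/m$, and it is at least $3.96/m$ if the pair is not heavy. So the pairs that are not heavy have weight at most $(2.5a^2-2e)/1.96<0.257a^2$. The heavy pairs thus have weight at least $0.74a^2$. Fix a node $p'=(\omega',y)$ that forms heavy pairs with nodes of total weight at least $0.74a$.

Let $p=(\omega,x)$ be one of these nodes, and let $C$ be the label of $pp'$. The piece $C$ is good for every node joined to $p$ or $p'$ with label $C$, and $g(C)<m$. So the nodes joined to both with label $C$ have weight at least $0.01m$. By (\ref{spread}), $x$ has at least
$$0.01m/\theta\ge L^7u/(160r)\ge\kappa h$$
neighbors in $C$ that lie in $N_C(y)\setminus Z_\omega$. By (\ref{few}), in each scenario all these vertices $x$ with label $C$ can be served by $C$ with leaves in $N_C(y)$. The sets $N_C(y)$ are pairwise disjoint, so this can be done simultaneously for all pieces $C$ incident with $y$.\q

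In the general case we use Claim \ref{gain} at each common step. The sum $a+b$ never increases. It starts below $N$, and it exceeds $u_J>e^{-L}N/200$ before every common step. So the total number of common steps is at most
$$1+\frac{r(L+6)}{1-2/L}\le rL+11r.$$
In the symmetric case with $B_Y=\emptyset$ we use Claim \ref{gain2} instead. Since $0.26<e^{-5/4}$, a common step with $k\le r$ pieces multiplies $a$ by at most $e^{-5k/(4r)}$. So the common steps use at most $\frac45r(L+6)+r\le\frac45rL+11r$ pieces. In both cases the procedure terminates.

It remains to select one scenario on each side. Consider a random $X$-scenario $\omega$. In each phase it is abandoned with probability at most $L^{-2}$, and its expected number of private steps is at most $u/h\le r/L$. Over all phases, it is abandoned with probability at most $2/L$, and it makes at most $2r$ private steps in expectation. At the end, $\E|U_\omega|\le u_J$. By Markov's inequality, some $X$-scenario $\omega$ is never abandoned, makes at most $8r$ private steps, and ends with $|U_\omega|\le4u_J\le e^{-L}N/25$. Choose a $Y$-scenario $\omega'$ in the same way.

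Let $E_X=U_\omega$ and $E_Y=U_{\omega'}$. Let $\F_1$ consist of $\cP_\omega$, $\cP_{\omega'}$ and the pieces of the common steps. The first two families together have at most $2\lceil28r\ln L\rceil+16r\le56r\ln L+18r$ pieces, so $\F_1$ has the required size. The set $B_X\setminus E_X$ is the union of the set supplied by Lemma \ref{start} and the $J$ sets served in the separate phases. Its load is therefore at most $1/8+J/\kappa\le1/4$. The same holds for $B_Y\setminus E_Y$.\q

\bigskip

{\bf Remarks.} The proof of Proposition \ref{lower} uses only that $X$ is a large independent set, since edges inside $Y$ can be given one extra color. It follows that the answer is $r\ln r+O(r\ln\ln r)$ for every large host graph that lies between $K_{n,n}$ and $K_{2n}$ and has an independent set of size $n/\ln r$. By Theorem \ref{complete}, this fails for $K_{2n}$ itself. The constant $4/5$ has not been optimized, and the asymptotic value of $cp(r)$ is not determined here. It would also be interesting to find the second-order term of $bcp(r)$, and to decide whether the upper bound in Theorem \ref{main} holds for all $n$.

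\end{document}
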